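\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\AAA}{\mathfrak A}
\newcommand{\BB}{\mathfrak B}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathscr C}
\newcommand{\SSS}{\mathscr S}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\emb}{\hookrightarrow}
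\newcommand{\ovt}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title[Realization of one-sided fundamental groups]{Realization of one-sided fundamental groups via Tomita bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which sets occur as the one-sided fundamental group
$\{t>0: M\emb M^t\}$ of a II$_1$ factor $M$ with separable predual. They are
$(0,\infty)$ and the analytic subsets of $[1,\infty)$ which contain $1$ and are
closed under sums and products. The countable ones had been realized by Popa and
Vaes. In particular, the invariant can equal $[1,\infty)$ and it need not be a
Borel set.

More generally, we characterize the relations $\{(i,j,t): M_i\emb M_j^t\}$ which
arise from Borel families of II$_1$ factors. Apart from being analytic, they obey
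only the rules imposed by direct sums and composition of embeddings.

The factors are corners of Fock space algebras, built from Tomita bimodules that we
attach to trees of real intervals. Morphisms of trees induce trace scaling
embeddings, and a deformation/rigidity argument recovers the scaling constant of an
arbitrary embedding from the trees.
\end{abstract}

\maketitle

\section{Introduction}

A unital embedding of a II$_1$ factor $N$ into an amplification $M^t$ of a II$_1$
factor $M$ is the same thing as an $N$-$M$ bimodule of right dimension $t$. Such
bimodules can be added and tensored, just as those of finite Jones index, but they
need not have conjugates. Their dimensions form the set
\[
  D(N,M)=\{t>0: N\emb M^t\}.
\]
The set $\FF_s(M)=D(M,M)$ was introduced by Ioana \cite[Definition 10.4]{Io} and is
called the \emph{one-sided fundamental group} of $M$. It is the counterpart for
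embeddings of the fundamental group $\FF(M)=\{t: M\cong M^t\}$ of Murray and von
Neumann \cite{MvN}. It contains $1$, it is closed under sums and products, and it
is either $(0,\infty)$ or contained in $[1,\infty)$.

The problem of finding the possible values of such invariants, on factors with
separable predual, goes back to \cite{MvN}. For $\FF(M)$, Popa realized every
countable subgroup of the positive reals \cite{PoI}. Popa and Vaes then realized
many uncountable ones, and observed that $\FF(M)$ is always a Borel set
\cite[Theorem 1.1, Proposition 2.1]{PV10}. For $\FF_s(M)$, the only values computed
before \cite{PV22} were $\N$ and $(0,\infty)$. In \cite[Theorem C]{PV22}, Popa and
Vaes realize every \emph{countable} semiring $\N\subset S\subset[1,\infty)$ by a free
product $*_{t\in S}M^{1/t}$. When $S$ is uncountable this free product is not
separable, and to our knowledge no uncountable value other than $(0,\infty)$ was
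known. In the same paper they realize many partial orders by the relations of
embedding and of stable embedding, and ask which orders can occur.

In this work we solve the realization problem for $\FF_s(M)$. Every semiring
$\N\subset S\subset[1,\infty)$ which is an analytic set, i.e., a continuous image of
a Polish space, is the one-sided fundamental group of a II$_1$ factor with separable
predual, and there are no other values except $(0,\infty)$
(Corollary~\ref{cor_onesided}). This is the one-point case of our main result
(Theorem~\ref{thm_main}), which prescribes all the sets $D(M_i,M_j)$ at once, for a
family of factors indexed by a standard Borel space.

The method comes from the realization of rigid C$^*$-tensor categories by Giorgetti
and Yuan \cite{GY}. They take a semifinite algebra whose trace records dimensions,
build a Tomita bimodule over it from a doubled set of \lq\lq letters'', and pass to the
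Fock space (cf.\ the operator-valued semicircular systems of Shlyakhtenko \cite{Sh}).
Operations on the base which are compatible with the letters then become non-unital
endomorphisms of the Fock space algebra, scaling the trace by their dimension. We
replace the discrete spectrum of the category by a tree of real intervals, so that a
single separable factor can carry uncountably many dimensions. The branches of the
tree store the witnesses for membership in an analytic set.

Several other ideas are borrowed. Reading scaling constants from an infinite measure
space placed next to a rigid algebra is the strategy of \cite{PV10}. Coding analytic
relations by maps between trees is due to Louveau and Rosendal \cite{LR}. Our
coefficient algebra is a factor from \cite{PV22}, and we locate it by Popa's
deformation/rigidity arguments \cite{PoI,PoGap}, as adapted to free constructions in
\cite{IPP,CH,KV}.

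The sections are arranged as follows. In Section~\ref{sec_prelim} we list the
necessary conditions on the sets $D(M_i,M_j)$ and recall the results that we quote.
In Section~\ref{sec_trees} we associate a II$_\infty$ factor $\Phi(\TT)$ to every
labelled tree $\TT$ (Theorem~\ref{thm_factor}), and an embedding to every morphism of
trees (Proposition~\ref{prop_functor}). In Section~\ref{sec_emb}, the core of the
paper, we prove a converse: the scaling constant of any embedding is a sum of numbers
$e^h$, where translation by $h$ carries each branch of the first tree into a branch of
the second (Theorem~\ref{thm_decomp}). In Section~\ref{sec_real} we choose the trees
and draw the conclusions. Appendix~\ref{sec_app} contains the deformation/rigidity
argument.

\section{Preliminaries}\label{sec_prelim}

All von Neumann algebras have separable predual. Homomorphisms are normal and
*-preserving, but not necessarily unital. We write
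$\mathcal N^\infty=\mathcal N\ovt B(\ell^2)$ and identify $\mathcal N$ with
$\mathcal N\otimes1$. Traces and expectations are extended to $\mathcal N^\infty$ in
the usual way. We put $\N=\{1,2,\dots\}$, and refer to \cite{Ke} for descriptive set
theory.

\subsection{Dimension systems}

\begin{definition}\label{def_system}
A \textbf{dimension system} on a standard Borel space $I$ is a family of (possibly
empty) sets $S(i,j)\subset(0,\infty)$, $i,j\in I$, such that
\begin{enumerate}
\item $1\in S(i,i)$ and $S(i,j)S(j,k)\subset S(i,k)$,
\item $S(i,j)$ is closed under finite sums and under sums of convergent series,
\item the set $\{(i,j,t): t\in S(i,j)\}$ is analytic.
\end{enumerate}
\end{definition}

Condition (2) says that $S(i,j)$ is closed under addition, and is either bounded away
from $0$ or equal to $(0,\infty)$. We call a family of II$_1$ factors $(M_i)_{i\in I}$
\textbf{Borel} if the $M_i$ have generating sequences of contractions whose *-moments
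are Borel functions of $i$.

\begin{proposition}\label{prop_necessary}
If $(M_i)_{i\in I}$ is a Borel family, then the sets $D(M_i,M_j)$ form a dimension
system.
\end{proposition}

\begin{proof}
Composition and direct sums of embeddings give (1) and (2). By Kaplansky's theorem,
every contraction in $M_n(\mathbb C)\otimes M_j$ is the limit of a sequence of
contractions, at successive $\|\cdot\|_2$-distances at most $2^{-k}$, whose entries are
*-polynomials in the generators with coefficients in $\Q+i\Q$. Sequences of matrices
of such polynomials form a standard Borel space of codes. Since norms are determined
by moments, the validity of a code and the *-moments of the coded elements are Borel
in $j$ and in the codes. Now $t\in D(M_i,M_j)$ if and only if, for some $n$, there are
a projection $p\in M_n(\mathbb C)\otimes M_j$ of trace $t$ and a sequence of
contractions in the corner defined by $p$ having the same normalized *-moments as the
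generators of $M_i$. Thus the set in (3) is a projection of a Borel set.
\end{proof}

\subsection{Tomita bimodules and Fock space}\label{sec_fock}

Let $\AAA$ be a von Neumann algebra with a normal semifinite faithful trace $\Tr$. Let
$\SSS$ be a countable set and let $\Lambda=\SSS\sqcup\overline\SSS$ be the doubled set
of letters, with involution $\alpha\mapsto\overline\alpha$. Suppose that
$\eta_\alpha:\AAA\to\AAA$, $\alpha\in\Lambda$, are normal completely positive maps with
\begin{equation}\label{eq_sym}
  \Tr(\eta_\alpha(x)y)=\Tr(x\,\eta_{\overline\alpha}(y)),\qquad x,y\in\AAA_+ .
\end{equation}
Let $H$ be the span of the symbols $x\xi_\alpha y$, with $x,y\in\AAA$ square
integrable, modulo the null vectors of the $\AAA$-valued inner product
\[
  \langle x\xi_\alpha y,x'\xi_{\alpha'}y'\rangle_\AAA
  =\delta_{\alpha,\alpha'}\,y^*\eta_\alpha(x^*x')y'.
\]
By \eqref{eq_sym}, the involution $x\xi_\alpha y\mapsto y^*\xi_{\overline\alpha}x^*$ is
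isometric for the scalar inner product $\Tr\langle\cdot,\cdot\rangle_\AAA$. Hence $H$
is a Tomita bimodule in the sense of \cite{GY}, with trivial one-parameter group. The
associated algebra $\Phi=\Phi(H)''$ is generated, on the Fock space of $H$, by $\AAA$
and the operators
\[
  c_\alpha=L(\xi_\alpha)+L(\xi_{\overline\alpha})^*=c_{\overline\alpha}^*,
\]
where $L$ denotes left creation. We use the following facts, see \cite[Section 2]{GY}
and \cite{Sh}.

\begin{enumerate}
\item[(F1)] There is a faithful normal conditional expectation $E:\Phi\to\AAA$, and
$\Tr\circ E$ is a trace, again denoted by $\Tr$. Let $\HH_\alpha$ be the Hilbert space
completion of the $\alpha$-summand of $H$. Then
\[
  L^2(\Phi)=L^2(\AAA)\oplus\bigoplus_{\mathbf w=\alpha_1\cdots\alpha_n}\HH_{\mathbf w},
  \qquad
  \HH_{\mathbf w}=\HH_{\alpha_1}\otimes_\AAA\cdots\otimes_\AAA\HH_{\alpha_n}.
\]
Right multiplication by $c_\alpha$ is the sum of a right creation and a right
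annihilation operator.
\item[(F2)] The moment $E(c_{\alpha_1}x_1\cdots x_{n-1}c_{\alpha_n})$, $x_l\in\AAA$, is
a sum over non-crossing pairings. Pairs are contracted, innermost first, by the rule
$c_{\overline\alpha}\,x\,c_{\alpha'}\mapsto\delta_{\alpha,\alpha'}\eta_\alpha(x)$.
\end{enumerate}

\subsection{The coefficient factor}

We fix once and for all the II$_1$ factor $(P,\tau)$ of \cite[Theorem D]{PV22}. It is
the crossed product of a generalized Bernoulli action of a group
$\Gamma_0\times\Gamma$. Here $\Gamma_0$ and $\Gamma$ are free products of two infinite
groups, and the stabilizer of every coordinate is isomorphic to $\Z/2\Z*\Z/3\Z$. We
need two properties.

\begin{enumerate}
\item[(P1)] If $P\emb P^t$, then $t\in\N$ and the embedding is unitarily conjugate to
$x\mapsto x\otimes1\in P\otimes M_t(\mathbb C)$.
\item[(P2)] $P$ contains commuting non-amenable subfactors $Q_1,Q_2$. It is generated
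by $Q_1\vee Q_2$ and by elements each of which commutes with some non-amenable
subfactor of $Q_1\vee Q_2$.
\end{enumerate}

The first is the statement of the quoted theorem. For the second, take
$Q_1=L(\Gamma_0)$, $Q_2=L(\Gamma)$ and the coordinate functions, each of which commutes
with the group factor of its stabilizer.

Let $\CC$ be the disjoint union of $\Q_{>0}$ and of the sets $\{0,1\}^k$, $k\geq1$. Its
elements are called \textbf{colours}. We call a bimodule \emph{coarse} if it embeds in
a multiple of the coarse bimodule.

\begin{lemma}\label{lem_masas}
There are Haar unitaries $u_a\in P$, $a\in\CC$, such that, with $B_a=\{u_a\}''$, the
$B_a$-$B_b$ bimodule $L^2(P)$ is coarse for $a\neq b$, and the $B_a$-$B_a$ bimodule
$L^2(P)\ominus L^2(B_a)$ is coarse.
\end{lemma}

\begin{proof}
By \cite{PoC}, every separable II$_1$ factor $P$ contains a hyperfinite subfactor $R$
such that the $R$-$R$ bimodule $L^2(P)\ominus L^2(R)$ is coarse. By \cite{Co} we can
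write $R=L(\Z\wr\Z)$. Identify $\CC$ with $\Z$, and let $u_a$ be the unitary of the
element $g_a=(a\delta_0,1)\in\Z\wr\Z$. It suffices to show that
$\langle g_a\rangle\times\langle g_b\rangle$ acts freely on the double coset of $x$,
unless $a=b$ and $x\in\langle g_a\rangle$.

Suppose that $g_a^nx=xg_b^m$ with $(n,m)\neq(0,0)$. Passing to the abelianization
$\Z^2$, we get $n=m$ and $a=b$. Write $x=fg_a^k$ with $f\in\bigoplus_\Z\Z$. Then $f$
commutes with $g_a^n$, so it is periodic and finitely supported. Hence it is trivial.
\end{proof}

The next lemma is well known.

\begin{lemma}\label{lem_gap}
Let $Q$ be a non-amenable II$_1$ factor. There are unitaries $y_1,\dots,y_n\in Q$ and
$C>0$ such that
\[
  \|\xi\|\leq C\sum_l\|y_l\xi-\xi y_l\|
\]
for every vector $\xi$ in a direct sum of $Q$-$Q$ bimodules of the form
$\LL\otimes_\BB\KK$, with $\BB$ abelian.
\end{lemma}

\begin{proof}
Since $\BB$ is amenable, $L^2(\BB)$ is weakly contained in $L^2(\BB)\otimes L^2(\BB)$.
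Weak containment is preserved by relative tensor products \cite{AD}, so
$\LL\otimes_\BB\KK$ is weakly contained in the coarse bimodule $\LL\otimes\KK$. If the
inequality failed for all choices, the coarse $Q$-$Q$ bimodule would have almost
central unit vectors. The factor $Q$ would then be amenable, by
\cite[Theorem 5.1]{Co}.
\end{proof}

\section{From labelled trees to operator algebras via Tomita bimodules}\label{sec_trees}

In a rooted tree, we denote the root by $o$, the parent of a vertex $v\neq o$ by $v^-$,
and the distance of $v$ from $o$ by $|v|$. A \emph{branch} is an infinite sequence
$(v_k)_{k\geq0}$ with $v_0=o$ and $v_{k+1}^-=v_k$.

\begin{definition}\label{def_tree}
A \textbf{labelled tree} is a countable rooted tree $\TT$, together with colours
$\kappa(v)\in\{0,1\}^{|v|}$ for $v\neq o$, and non-empty open intervals $J_v\subset\R$
such that $J_o=\R$ and $J_v\subset J_{v^-}$.

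A \textbf{morphism of shift} $h\in\R$ is an injective map $\pi:\TT_1\to\TT_2$ which
preserves the root, parents and colours, and satisfies $J_v+h\subset J_{\pi(v)}$ for
all $v$.
\end{definition}

\begin{notation}
Let $\TT$ be a labelled tree.
\begin{enumerate}
\item Let $Y=\{(r,v): v\in\TT,\ r\in J_v\}$, with the measure $\nu$ given by $e^r\,dr$
on each interval. Put $A=L^\infty(Y,\nu)$, $\AAA=A\ovt P$ and $\Tr=\nu\otimes\tau$. For
$a\in\CC$, let $E_a$ be the trace preserving expectation of $\AAA$ onto the abelian
algebra $\BB_a=A\ovt B_a$.
\item The set $\SSS$ consists of the following partial bijections of $Y$. For
$v\neq o$, the \emph{edge}
\[
  \mathsf e_v:(r,v)\mapsto(r,v^-),\qquad r\in J_v,
\]
has colour $\kappa(v)$. For $v\in\TT$ and $q\in\Q_{>0}$, the \emph{translation}
\[
  \mathsf t_{v,q}:(r,v)\mapsto(r+q,v),\qquad r\in J_v\cap(J_v-q),
\]
has colour $q$. Translations with empty domain are kept as formal letters.
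\item The letter $\overline\alpha$ is the inverse of $\alpha$ and has the same colour.
Every $\alpha\in\Lambda$ multiplies $\nu$ by a constant $\lambda_\alpha$, which is $1$
for edges and $e^q$ for $\mathsf t_{v,q}$. We set $\deg\alpha=1$ on $\SSS$ and
$\deg\alpha=-1$ on $\overline\SSS$, and extend $\deg$ additively to words.
\item The letters in $\SSS$ of colour $a$ have disjoint domains. Their union is a
partial map $\phi_a$ of $Y$. A function composed with a partial map is always extended
by zero.
\end{enumerate}
\end{notation}

Fix a complex number $z$ of modulus one which is not a root of unity. For
$\alpha\in\Lambda$ of colour $a$, define a homomorphism $\beta_\alpha:\BB_a\to\BB_a$
and a completely positive map $\eta_\alpha:\AAA\to\AAA$ by
\[
  \beta_\alpha(fu_a^n)=z^{n\deg\alpha}(f\circ\overline\alpha)\,u_a^n\quad(f\in A),
  \qquad
  \eta_\alpha=\lambda_\alpha^{1/2}\,\beta_{\overline\alpha}\circ E_a .
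\]
We have $\Tr(\beta_{\overline\alpha}(x)y)=\lambda_\alpha^{-1}\Tr(x\beta_\alpha(y))$ for
positive $x,y\in\BB_a$, which gives \eqref{eq_sym}. Let $\Phi=\Phi(\TT)$ be the
resulting algebra of Section~\ref{sec_fock}.

For $x\in\BB_a$, the vector $\xi_\alpha x-\beta_\alpha(x)\xi_\alpha$ has inner product
zero with itself. It follows that
\begin{equation}\label{eq_rel}
  fc_\alpha=c_\alpha(f\circ\alpha)\quad(f\in A),\qquad
  c_\alpha u_a=z^{\deg\alpha}u_ac_\alpha .
\end{equation}
Since $E(c_\alpha^*c_\alpha)=\lambda_\alpha^{1/2}1_{\dom\alpha}$, we also have, for
$f\in A$,
\begin{equation}\label{eq_support}
  c_\alpha f=0\iff f1_{\dom\alpha}=0.
\end{equation}
Finally, the formula for $\eta_\alpha$ shows that
\begin{equation}\label{eq_induced}
  \HH_\alpha\cong L^2(\AAA)\otimes_{\BB_a}1_{\dom\alpha}L^2(\AAA),
\end{equation}
where $\BB_a$ acts on the second factor through $\beta_{\overline\alpha}$.

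\begin{lemma}\label{lem_commutant}
Let $Q$ be a non-amenable II$_1$ factor and $\rho:Q\to\AAA^\infty$ a homomorphism. If
$x\in\rho(1)\Phi^\infty\rho(1)$ commutes with $\rho(Q)$ and $\Tr(x^*x)<\infty$, then
$x\in\AAA^\infty$.
\end{lemma}

\begin{proof}
The element $x-E(x)$ is a central vector of the $Q$-$Q$ bimodule
\[
  \rho(1)\big(L^2(\Phi^\infty)\ominus L^2(\AAA^\infty)\big)\rho(1).
\]
Apply \eqref{eq_induced} to the first letter of each word in (F1). This writes the
bimodule in the form considered in Lemma~\ref{lem_gap}, so $x=E(x)$.
\end{proof}

\begin{theorem}\label{thm_factor}
We have $P'\cap\Phi(\TT)=A$, and $\Phi(\TT)$ is a factor of type II$_\infty$.
\end{theorem}

\begin{proof}
Let $x\in P'\cap\Phi$. For every projection $p\in A$ of finite trace,
Lemma~\ref{lem_commutant} gives $pxp\in\AAA$. Hence $x\in P'\cap\AAA=A$.

If $f\in A$ is central in $\Phi$, then $f\circ\alpha=f$ on $\dom\alpha$ for every
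letter, by \eqref{eq_rel} and \eqref{eq_support}. The translations force $f$ to be
constant on each interval, and the edges force these constants to agree. So $\Phi$ is a
factor. Its trace is infinite, and its finite corners $p\Phi p$, $0\neq p\in A$,
contain copies of $P$.
\end{proof}

Let $p_o\in A$ be the indicator function of $(-\infty,0)\times\{o\}$, which has trace
one. We define the II$_1$ factor
\[
  M(\TT)=p_o\Phi(\TT)p_o .
\]
Since $\Phi(\TT)\cong M(\TT)^\infty$, we have $M(\TT_1)\emb M(\TT_2)^t$ if and only if
there is a homomorphism $\theta:\Phi(\TT_1)\to\Phi(\TT_2)$ with $\Tr\circ\theta=t\Tr$.
When two trees are involved, we index the associated objects by $1$ and $2$.

\begin{proposition}\label{prop_functor}
A morphism $\pi:\TT_1\to\TT_2$ of shift $h$ induces a homomorphism
$\theta:\Phi(\TT_1)\to\Phi(\TT_2)$ with $\Tr\circ\theta=e^h\Tr$.
\end{proposition}

\begin{proof}
The map $g(r,v)=(r+h,\pi(v))$ is injective and multiplies the measure by $e^h$. With
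$p=1_{gY_1}$, it gives an isomorphism $g_*:\AAA_1\to p\AAA_2$ such that
$\Tr\circ g_*=e^h\Tr$.

Extend $\pi$ to letters by $\mathsf e_v\mapsto\mathsf e_{\pi(v)}$,
$\mathsf t_{v,q}\mapsto\mathsf t_{\pi(v),q}$ and conjugation. This extension is
injective, and it preserves colours and the constants $\lambda_\alpha$. The part of
$\pi(\alpha)$ which starts and ends in $gY_1$ is exactly $g\alpha g^{-1}$. Therefore
\[
  p\,\eta_{\pi(\alpha)}(g_*(x))=g_*(\eta_\alpha(x)),\qquad x\in\AAA_1 .
\]
By (F2), the moments of the operators $pc_{\pi(\alpha)}p$ with coefficients in
$p\AAA_2$ are the images under $g_*$ of the moments of the $c_\alpha$. Both
expectations are faithful and normal. So $g_*$ extends to a homomorphism $\theta$ with
$\theta(c_\alpha)=pc_{\pi(\alpha)}p$ and $E\circ\theta=g_*\circ E$.
\end{proof}

The following lemma explains the role of the colours: the second relation in
\eqref{eq_rel} forces a version of the first.

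\begin{lemma}\label{lem_colour}
If $x\in\Phi^\infty$ satisfies $xu_a=zu_ax$, then $fx=x(f\circ\phi_a)$ for all
$f\in A$.
\end{lemma}

\begin{proof}
Take matrix entries and multiply by projections in $A$ of finite trace. This reduces
the statement to vectors $\xi\in L^2(\Phi)$ with $\xi u_a=zu_a\xi$. By (F1) we may
assume that $0\neq\xi\in\HH_{\mathbf w}$, where $\mathbf w=\alpha_1\cdots\alpha_n$ is a
possibly empty word, with colours $a_1,\dots,a_n$.

Regard $\mathbf w$ also as the partial map $\alpha_1\circ\cdots\circ\alpha_n$. By
\eqref{eq_induced},
\[
  \HH_{\mathbf w}\cong L^2(\dom\mathbf w)\otimes
  \big(L^2(P)\otimes_{B_{a_1}}L^2(P)\otimes_{B_{a_2}}\cdots\otimes_{B_{a_n}}L^2(P)\big).
\]
Here $f\xi=\xi(f\circ\mathbf w)$ for $f\in A$, and the $l$-th relative tensor product is
twisted by the rule
$\zeta\otimes u_{a_l}\zeta'=z^{\deg\alpha_l}\zeta u_{a_l}\otimes\zeta'$.

Apply Lemma~\ref{lem_masas} to the $n+1$ copies of $L^2(P)$, viewed as bimodules over
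the consecutive algebras in the list $B_a,B_{a_1},\dots,B_{a_n},B_a$. A tensor product
with a coarse factor is coarse. Hence $\HH_{\mathbf w}$ is a coarse $B_a$-$B_a$
bimodule, except for one summand which is present only if all $a_l=a$. On that summand
$\zeta u_a=z^{\deg\mathbf w}u_a\zeta$. On a coarse bimodule, the unitary
$\zeta\mapsto u_a^*\zeta u_a$ has no eigenvectors. We conclude that all letters of
$\mathbf w$ have colour $a$, and that $\deg\mathbf w=1$.

It remains to see that such a word is a restriction of $\phi_a$. If $a\in\Q_{>0}$,
then $\mathbf w$ keeps the vertex fixed and translates by $a$. If $a\in\{0,1\}^k$, then
$\mathbf w$ keeps $r$ fixed and moves alternately from level $k$ to level $k-1$ and
back. It therefore starts at a vertex $v$ of colour $a$, visits only $v^-$ and its
children, and ends at $v^-$.
\end{proof}

\section{Arbitrary embeddings of $\Phi(\TT)$}\label{sec_emb}

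Throughout this section, $\TT_1$ and $\TT_2$ are labelled trees and
$\theta:\Phi_1\to\Phi_2$ is a homomorphism with $\Tr\circ\theta=t\Tr$, $t>0$.

Choose projections $p_n\in A_1$ of finite trace with sum $1$. Apply
Proposition~\ref{prop_position} of the appendix to each of the maps
$P\ni x\mapsto\theta(p_nx)$. Make the right supports of the resulting partial
isometries orthogonal, using isometries of $\ell^2$, and add them. After conjugating by
the sum, we may assume that
\begin{equation}\label{eq_normal}
  \theta:\Phi_1\to\Phi_2^\infty,\qquad \theta(1)\in A_2^\infty,\qquad
  \theta(x)=\theta(1)x\quad(x\in P).
\end{equation}
Then $\theta(A_1)$ commutes with $P$, so $\theta(A_1)\subset A_2^\infty$ by
Theorem~\ref{thm_factor}. In particular $\theta(A_1)$ commutes with $A_2$. Hence there
is a projection valued measure $\Pi$ on $Y_1\times Y_2$, with values in $A_2^\infty$,
such that
\[
  \Pi(F_1\times F_2)=\theta(1_{F_1})1_{F_2}.
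\]
Let $\mu=\Tr\circ\Pi$. Its first marginal is $t\nu_1$.

Since $A_2^\infty=L^\infty(Y_2,B(\ell^2))$, we can disintegrate $\theta|_{A_1}$ into
projection valued measures on $Y_1$, indexed by $\omega\in Y_2$. Taking ranks, we get
\begin{equation}\label{eq_disint}
  \mu=\int_{Y_2}\mu_\omega\otimes\delta_\omega\,d\nu_2(\omega),
\end{equation}
where each $\mu_\omega$ is a measure on $Y_1$ with values in $\{0,1,\dots,\infty\}$. The
countably many sets $(J_v\cap(-\infty,n))\times\{v\}$, $n\in\N$, have finite
$\nu_1$-measure. So, for almost every $\omega$, the restriction of $\mu_\omega$ to each
of them is a finite sum of Dirac masses.

\begin{lemma}\label{lem_transport}
Let $\alpha\in\SSS_1$ have colour $a$, and let $T=\alpha\times\phi_a$, where $\phi_a$ is
the partial map of $Y_2$. Then
\begin{enumerate}
\item $\mu\big(\dom\alpha\times(Y_2\setminus\dom\phi_a)\big)=0$,
\item a Borel set $F\subset\ran\alpha\times Y_2$ is $\mu$-null if and only if $T^{-1}F$
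is $\mu$-null.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=\theta(c_\alpha)$. By \eqref{eq_rel} and \eqref{eq_normal} we have $cu_a=zu_ac$.
Lemma~\ref{lem_colour} and \eqref{eq_rel} then give
\begin{equation}\label{eq_intertwine}
  \Pi(F)\,c=c\,\Pi(T^{-1}F)
\end{equation}
for all rectangles $F$, hence for all Borel sets $F$.

We claim that $c\,\Pi(F)=0$ implies $\Pi(F)=0$, whenever $F\subset\dom\alpha\times Y_2$.
Let $p$ be the supremum of the projections $u^*su$, where $s$ is the right support of
$c_\alpha$ and $u$ runs through the unitaries of $P$. Then $p\in P'\cap\Phi_1=A_1$ and
$c_\alpha(1-p)=0$, so $p\geq1_{\dom\alpha}$ by \eqref{eq_support}. As $\Pi(F)$ commutes
with $\theta(P)$, the equality $c\,\Pi(F)=0$ implies $\theta(p)\Pi(F)=0$. This proves
the claim. The same argument for $\overline\alpha$ shows that $\Pi(F)c=0$ implies
$\Pi(F)=0$, whenever $F\subset\ran\alpha\times Y_2$.

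Now (2) follows from \eqref{eq_intertwine}. Taking $F=Y_1\times Y_2$ in
\eqref{eq_intertwine} gives $c=c\,\Pi(\dom T)$, and (1) follows from the claim.
\end{proof}

For $v\in\TT_1$, $w\in\TT_2$ and $h\in\R$, consider the segment
\[
  \ell(v,w,h)=\{((r-h,v),(r,w)): r\in(J_v+h)\cap J_w\}\subset Y_1\times Y_2 .
\]
Let $\RR$ be the set of triples $(v,w,h)$ whose segment has positive $\mu$-measure. It
is countable, because $\mu$ is $\sigma$-finite.

\begin{lemma}\label{lem_segments}
The measure $\mu$ is concentrated on the segments indexed by $\RR$. If $(v,w,h)\in\RR$,
then $J_v+h\subset J_w$, and on $\ell(v,w,h)$ we have $d\mu=n(r)e^r\,dr$, with
$n(r)\in\N$ for almost every $r\in J_v+h$.
\end{lemma}

\begin{proof}
Fix $v$ and $w$. In the coordinates $(r,h)$ used above, the part of $\mu$ lying over
$(v,w)$ is a measure $m$ on the open set $\Omega=\{(r,h):r-h\in J_v\}$. By
\eqref{eq_disint}, $dm=e^r\,dm_r(h)\,dr$. Here $m_r$ is integer valued and finite on
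bounded sets, and $m_r=0$ for $r\notin J_w$.

Let $q\in\Q_{>0}$ and let $F$ be a Borel set such that $F$ and $F+(q,0)$ lie in
$\Omega$. Apply Lemma~\ref{lem_transport} to $\mathsf t_{v,q}$. By (1), the part of $F$
where $r+q\notin J_w$ is null. So (2) gives
\begin{equation}\label{eq_quasi}
  m(F)=0\iff m(F+(q,0))=0 .
\end{equation}

Let $W$ be an open interval and $U$ a Borel set with $W\times U\subset\Omega$. Put
$Z=\{r\in W: m_r(U)>0\}$. The set $(W\setminus Z)\times U$ is null. By
\eqref{eq_quasi}, $Z\cap((W\setminus Z)+q)$ has Lebesgue measure zero for all $q\in\Q$.
Hence
\begin{equation}\label{eq_zeroone}
  Z\text{ is null or conull in }W .
\end{equation}

Take first for $W$ and $U$ bounded open intervals with rational endpoints. The support
of $m_r|_U$ is finite, so it is determined by the rational open subintervals of $U$
which it meets. Applying \eqref{eq_zeroone} to these subintervals, we see that this
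support is the same for almost all $r\in W$. Countably many such rectangles cover
$\Omega$. Thus $m$ is concentrated on countably many values of $h$, which is the first
assertion.

Now let $(v,w,h)\in\RR$, and apply \eqref{eq_zeroone} with $U=\{h\}$ and $W=J_v+h$. We
find that $n(r)=m_r(\{h\})$ is a positive integer for almost all $r\in J_v+h$. In
particular almost every point of $J_v+h$ lies in $J_w$. Both are open intervals, so
$J_v+h\subset J_w$.
\end{proof}

\begin{theorem}\label{thm_decomp}
If $M(\TT_1)\emb M(\TT_2)^t$, then $t=\sum_le^{h_l}$ for a finite or infinite sequence
of real numbers $h_l$, each of which has the following property. For every branch
$(v_k)$ of $\TT_1$ there is a branch $(w_k)$ of $\TT_2$ such that
\[
  \kappa(w_k)=\kappa(v_k)\quad\text{and}\quad J_{v_k}+h_l\subset J_{w_k}
  \qquad\text{for all }k\geq1 .
\]
\end{theorem}

\begin{proof}
Write $n_{w,h}$ for the function $n$ attached to $(o,w,h)\in\RR$ by
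Lemma~\ref{lem_segments}. Computing the first marginal of $\mu$ over the root, we get
\[
  te^r=\sum_{(o,w,h)\in\RR}n_{w,h}(r+h)\,e^{r+h}
\]
for almost every $r\in\R$. Choose such an $r$, for which all the coefficients are
positive integers, and divide by $e^r$. Listing each $h$ with its multiplicity, we
obtain $t=\sum_le^{h_l}$.

Fix $(o,w_0,h)\in\RR$ and a branch $(v_k)$. Suppose that $(v_k,w_k,h)\in\RR$. Let $F$ be
the part of $\ell(v_k,w_k,h)$ where $r-h\in J_{v_{k+1}}$. It is not null, by
Lemma~\ref{lem_segments}. Apply Lemma~\ref{lem_transport}(2) to $\mathsf e_{v_{k+1}}$.
The set $T^{-1}F$ is not null, and it is covered by the segments $\ell(v_{k+1},w,h)$,
where $w$ runs through the children of $w_k$ of colour $\kappa(v_{k+1})$. Hence
$(v_{k+1},w_{k+1},h)\in\RR$ for one such child $w_{k+1}$.

This defines $(w_k)$ by induction. Colours determine levels, so $w_0=o$ and $(w_k)$ is
a branch. The inclusions of intervals hold by Lemma~\ref{lem_segments}.
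\end{proof}

\section{Realization of dimension systems}\label{sec_real}

Let $S$ be a dimension system on a non-empty standard Borel space $I$. We identify $I$
with a Borel subset of $\{0,1\}^\N$, and write $x|_k$ for the first $k$ terms of a
sequence $x$. The set $\{(i,j,h): e^h\in S(i,j)\}$ is non-empty and analytic. It is
therefore the image of a continuous map
\[
  \N^\N\ni\sigma\longmapsto(\partial_0\sigma,\partial_1\sigma,h(\sigma))
  \in\{0,1\}^\N\times\{0,1\}^\N\times\R .
\]
We think of $\sigma$ as an arrow from $\partial_0\sigma$ to $\partial_1\sigma$, of
dimension $e^{h(\sigma)}$. Our trees consist of finite approximations to composable
strings of arrows.

\begin{notation}
Let $k\geq1$.
\begin{enumerate}
\item A \emph{$k$-arrow} is a tuple of the form
\[
  b=[\sigma]_k=\big(\sigma|_k,\ (\partial_0\sigma)|_k,\ (\partial_1\sigma)|_k,\
  \lfloor2^kh(\sigma)\rfloor\big),\qquad\sigma\in\N^\N .
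\]
It starts at its second entry and ends at its third entry. If $m$ is its last entry, we
put $\Delta_b=[2^{-k}m,2^{-k}(m+1)]$, so that $h(\sigma)\in\Delta_b$. There are
countably many $k$-arrows, and $[\sigma]_{k+1}$ determines its \emph{truncation}
$[\sigma]_k$.
\item A \emph{$k$-path} is a tuple $v=(a;b_1,\dots,b_n)$, with $a\in\{0,1\}^k$ and
$n\geq0$, where $b_1$ starts at $a$ and each further $k$-arrow starts where the previous
one ends. The path ends where $b_n$ ends, or at $a$ if $n=0$. We put
\[
  \kappa(v)=a,\qquad J_v=(-2^{-k},2^{-k})+\Delta_{b_1}+\dots+\Delta_{b_n}.
\]
\item Let $\TT$ be the tree whose vertices at level $k$ are the $k$-paths. The parent of
a $(k+1)$-path is obtained by truncating all its entries, and the parent of a $1$-path
is the root. Truncation enlarges the intervals, so $\TT$ is a labelled tree.
\item For $j\in I$, let $\TT_j\subset\TT$ be the subtree consisting of the root and of
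the $k$-paths which end at $j|_k$, for all $k\geq1$. Put $M_j=M(\TT_j)$.
\end{enumerate}
\end{notation}

\begin{lemma}\label{lem_lower}
$S(i,j)\subset D(M_i,M_j)$.
\end{lemma}

\begin{proof}
Let $t\in S(i,j)$. Choose $\sigma$ with $\partial_0\sigma=i$, $\partial_1\sigma=j$ and
$e^{h(\sigma)}=t$. Define $\pi:\TT_i\to\TT_j$ by $\pi(o)=o$ and, at level $k$, by
\[
  \pi(a;b_1,\dots,b_n)=(a;b_1,\dots,b_n,[\sigma]_k).
\]
This map is injective and preserves parents and colours. Since
$h(\sigma)\in\Delta_{[\sigma]_k}$, it is a morphism of shift $h(\sigma)$.
Proposition~\ref{prop_functor} gives $M_i\emb M_j^t$.
\end{proof}

\begin{lemma}\label{lem_upper}
$D(M_i,M_j)\subset S(i,j)$.
\end{lemma}

\begin{proof}
Let $t\in D(M_i,M_j)$, and write $t=\sum_le^{h_l}$ as in Theorem~\ref{thm_decomp}. By
Definition~\ref{def_system}(2), it suffices to show that $e^h\in S(i,j)$ for each
$h=h_l$.

The paths without arrows $v_k=(i|_k)$ form a branch of $\TT_i$, and $0\in J_{v_k}$. So
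there is a branch of $\TT_j$ of the form
\[
  w_k=(i|_k;b_1^k,\dots,b_n^k),\qquad h\in J_{w_k}.
\]
The number $n$ does not depend on $k$, since truncation preserves it.

For $1\leq m\leq n$, write $b_m^k=[\sigma_m^k]_k$. Then $[\sigma_m^{k'}]_k=b_m^k$ for
$k'\geq k$. In particular $\sigma_m^k$ converges to some $\sigma_m\in\N^\N$ as
$k\to\infty$. By continuity, $b_m^k$ starts at $(\partial_0\sigma_m)|_k$ and ends at
$(\partial_1\sigma_m)|_k$, and $h(\sigma_m)\in\Delta_{b_m^k}$. Thus both $h$ and
$\sum_mh(\sigma_m)$ lie in $J_{w_k}$, which has length $(n+2)2^{-k}$. Therefore
$h=\sum_mh(\sigma_m)$.

If $n=0$, then $i=j$ and $e^h=1$. If $n\geq1$, then $\partial_0\sigma_1=i$,
$\partial_1\sigma_m=\partial_0\sigma_{m+1}$ for $m<n$, and $\partial_1\sigma_n=j$. In
both cases $e^h\in S(i,j)$, by Definition~\ref{def_system}(1).
\end{proof}

\begin{lemma}\label{lem_borel}
The family $(M_j)_{j\in I}$ is Borel.
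\end{lemma}

\begin{proof}
For every vertex $v\in\TT$, choose a countable self-adjoint set of contractions in
$\Phi(\TT)$ which consists of generators of $\AAA1_{J_v\times\{v\}}$ and of non-zero
scalar multiples of the $c_\alpha$, $c_\alpha^*$, for $\alpha=\mathsf t_{v,q}$ and (if
$v\neq o$) $\alpha=\mathsf e_v$. The inclusion $\TT_j\subset\TT$ is a morphism of shift
$0$. By the proof of Proposition~\ref{prop_functor}, it identifies $\Phi(\TT_j)$, with
its trace, with the subalgebra generated by the elements attached to the vertices of
$\TT_j$.

Enumerate all monomials $x$ in the chosen elements. Put $x(j)=p_oxp_o$ if all the
vertices involved in $x$ lie in $\TT_j$, and $x(j)=0$ otherwise. The $x(j)$ generate
$M_j$. The condition $v\in\TT_j$ depends only on the first $|v|$ terms of $j$, so each
*-moment is a continuous function of $j$.
\end{proof}

Together with Proposition~\ref{prop_necessary}, the last three lemmas prove our main
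result.

\begin{theorem}\label{thm_main}
Let $I$ be a standard Borel space and let $S(i,j)\subset(0,\infty)$, $i,j\in I$. The
following are equivalent.
\begin{enumerate}
\item $S$ is a dimension system.
\item There is a Borel family $(M_i)_{i\in I}$ of II$_1$ factors with separable predual
such that $M_i\emb M_j^t$ if and only if $t\in S(i,j)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor_onesided}
A set $S$ is the one-sided fundamental group of a II$_1$ factor with separable predual
if and only if either $S=(0,\infty)$, or $S$ is an analytic subset of $[1,\infty)$ which
contains $1$ and is closed under sums and products.
\end{corollary}

\begin{proof}
These are the dimension systems on a point. Indeed, if such a system contains some
$t<1$, then it contains all powers of $t$, so it is not bounded away from $0$.
\end{proof}

\begin{example}
There is a separable II$_1$ factor $M$ which embeds into $M^t$ exactly when $t\geq1$.
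Moreover, for every analytic set $C\subset[\sqrt2,2)$, the set
$\{1\}\cup C\cup[2,\infty)$ is a one-sided fundamental group. So $\FF_s(M)$ can meet an
interval in any prescribed Cantor set, and, unlike $\FF(M)$, it need not be Borel.
\end{example}

\begin{corollary}\label{cor_families}
The following can be realized by II$_1$ factors with separable predual.
\begin{enumerate}
\item Every analytic set $C\subset(0,\infty)$ which is closed under addition and bounded
away from $0$ is of the form $D(N,M)$.
\item For every Polish metric space $(I,d)$, there is a Borel family such that
$M_i\emb M_j^t$ if and only if $t\geq e^{d(i,j)}$.
\item Let $\leq_1$ and $\leq_2$ be analytic preorders on a standard Borel space, with
$\leq_1$ contained in $\leq_2$. There is a Borel family such that $M_i\emb M_j$ if and
only if $i\leq_1j$, while $M_i$ embeds into some amplification of $M_j$ if and only if
$i\leq_2j$.
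\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $I=\{0,1\}$, $S(0,0)=S(1,1)=\N$, $S(0,1)=C$ and $S(1,0)=\emptyset$. For
(2), take $S(i,j)=[e^{d(i,j)},\infty)$. For (3), let $S(i,j)$ contain $1$ when
$i\leq_1j$, the integers $n\geq2$ when $i\leq_2j$, and nothing else.
\end{proof}

\begin{remark}
By Proposition~\ref{prop_necessary}, the pairs in (3) are the only ones which arise from
Borel families. When the two preorders coincide, factors as in (3) can also be obtained
from \cite[Theorem E]{PV22} and the universality of embeddability between countable
groups \cite{Wi}.
\end{remark}

We do not know whether the factors in Corollary~\ref{cor_onesided} can always be chosen
to be group von Neumann algebras. Nor do we have a description of the sets obtained when
only embeddings of finite index are allowed.

\appendix
\section{The position of the coefficient factor}\label{sec_app}

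Fix a labelled tree and let $\Phi=\Phi(\TT)$. We adapt the arguments of
\cite{PoI,PoGap,IPP} to this semifinite algebra; see \cite{CH} for amalgamated free
products and \cite{KV} for semicircular systems over a finite base.

Let $\widetilde\Phi$ be the Fock space algebra of $H\oplus H$, with generators
$c_\alpha$ and $d_\alpha$. It contains $\Phi$, and a second copy $\Psi$ of $\Phi$
generated by $\AAA$ and the $d_\alpha$. Second quantization of real orthogonal
$2\times2$ matrices gives trace preserving automorphisms $\vartheta_s$, $s\in\R$, and
$\gamma$ of $\widetilde\Phi$. They fix $\AAA$ pointwise and satisfy
\begin{gather*}
  \vartheta_s(c_\alpha)=\cos(s)c_\alpha+\sin(s)d_\alpha,\qquad
  \vartheta_s(d_\alpha)=-\sin(s)c_\alpha+\cos(s)d_\alpha,\\
  \gamma(c_\alpha)=c_\alpha,\qquad\gamma(d_\alpha)=-d_\alpha .
\end{gather*}
Thus $\gamma\vartheta_s=\vartheta_{-s}\gamma$ and $\vartheta_{\pi/2}(\Phi)=\Psi$. If
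$E_\Phi$ is the trace preserving expectation onto $\Phi$, then $E_\Phi\vartheta_s$ acts
as $\cos^n(s)$ on the words of length $n$ in $L^2(\Phi)$.

Let $\HH$ be the Hilbert space completion of the second copy of $H$. Cutting every word
at its first letter from the second copy, we get from (F1)
\begin{align}
  L^2(\widetilde\Phi)\ominus L^2(\Phi)
    &\cong L^2(\Phi)\otimes_\AAA\HH\otimes_\AAA L^2(\widetilde\Phi)
    &&\text{as $\Phi$-$\Phi$ bimodules},\label{eq_bim1}\\
  L^2(\widetilde\Phi)&\cong L^2(\Phi)\otimes_\AAA\KK
    &&\text{as $\Phi$-$\Psi$ bimodules},\label{eq_bim2}
\end{align}
where $\KK=L^2(\AAA)\oplus(\HH\otimes_\AAA L^2(\widetilde\Phi))\subset
L^2(\widetilde\Phi)$. By \eqref{eq_induced}, the bimodule \eqref{eq_bim1} is a direct
sum of relative tensor products over abelian algebras. So Lemma~\ref{lem_gap} applies to
it, for every non-amenable subfactor of a finite corner of $\Phi$.

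\begin{lemma}\label{lem_uniform}
Let $p\in\Phi$ be a projection of finite trace, and let $N_1,N_2\subset p\Phi p$ be
commuting II$_1$ subfactors with unit $p$, with $N_1$ non-amenable. Then
$\|\vartheta_s(y)-y\|_2\to0$ as $s\to0$, uniformly on the unitaries $y$ of $N_2$.
\end{lemma}

\begin{proof}
Take $y_1,\dots,y_n\in N_1$ and $C$ as in Lemma~\ref{lem_gap}. Put
$\xi=p\vartheta_s(y)p-E_\Phi(p\vartheta_s(y)p)$. Since $\vartheta_s(y_l)$ commutes with
$\vartheta_s(y)$, we have $\|y_l\xi-\xi y_l\|_2\leq2\|\vartheta_s(y_l)-y_l\|_2$. Also
$\|\vartheta_s(y)-p\vartheta_s(y)p\|_2\leq2\|\vartheta_s(p)-p\|_2$. Therefore
\[
  \|\vartheta_s(y)-E_\Phi\vartheta_s(y)\|_2
  \leq2\|\vartheta_s(p)-p\|_2+2C\sum_l\|\vartheta_s(y_l)-y_l\|_2 ,
\]
and the right hand side tends to $0$ independently of $y$. Let $y^{(k)}$ be the
component of $y$ on the words of length $k$. For $|s|\leq\pi/2$,
\begin{align*}
  \|\vartheta_s(y)-y\|_2^2&=2\sum_k(1-\cos^ks)\|y^{(k)}\|_2^2\\
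  &\leq2\sum_k(1-\cos^{2k}s)\|y^{(k)}\|_2^2
  =2\|\vartheta_s(y)-E_\Phi\vartheta_s(y)\|_2^2 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem_intertwine}
Let $p\in\Phi$ be a non-zero projection of finite trace, and let $N\subset p\Phi p$ be a
non-amenable subfactor with unit $p$. Suppose that $\vartheta_s\to\mathrm{id}$ in
$\|\cdot\|_2$, uniformly on the unitaries of $N$. Then there is a non-zero partial
isometry $w\in\Phi^\infty$ such that
\[
  ww^*\in(N'\cap p\Phi p)\otimes e_{11},\qquad w^*Nw\subset\AAA^\infty .
\]
\end{lemma}

\begin{proof}
Choose $s=\pi/2^n$, $n\geq1$, with $\|\vartheta_s(y)-y\|_2\leq\|p\|_2/2$ for all
unitaries $y\in N$. The $\|\cdot\|_2$-closed convex hull of the elements
$y^*\vartheta_s(y)$ lies within $\|p\|_2/2$ of $p$. Its element of least norm is thus
non-zero, and it is fixed by the maps $\xi\mapsto y^*\xi\vartheta_s(y)$. Its polar part
is a non-zero partial isometry $v$ with
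\begin{equation}\label{eq_v}
  v\in p\widetilde\Phi\vartheta_s(p),\qquad yv=v\vartheta_s(y)\quad(y\in N).
\end{equation}
The projection $vv^*$ commutes with $N$. By \eqref{eq_bim1} and Lemma~\ref{lem_gap} it
lies in $\Phi$, so it is fixed by $\gamma$. Hence $\vartheta_s(\gamma(v^*)v)$ is a
non-zero partial isometry, and it satisfies \eqref{eq_v} with $2s$ in place of $s$. By
iteration, we may assume that $s=\pi/2$.

By \eqref{eq_bim2}, $v$ is a non-zero $N$-central vector in
$pL^2(\Phi)\otimes_\AAA\KK\vartheta_{\pi/2}(p)$, where $N$ acts on the right through
$\vartheta_{\pi/2}$. As a left $\AAA$-module, $\KK\vartheta_{\pi/2}(p)$ is isomorphic to
$(1\otimes e_{11})L^2(\AAA^\infty)e$ for a projection $e\in\AAA^\infty$. The right
action of $N$ is then given by a homomorphism $\rho:N\to\AAA^\infty$ with $\rho(1)=e$.
So $v$ corresponds to a non-zero vector
\[
  \xi\in(p\otimes e_{11})L^2(\Phi^\infty)e,\qquad y\xi=\xi\rho(y)\quad(y\in N).
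\]
Let $w$ be its polar part. Then $yw=w\rho(y)$ and $ww^*\leq p\otimes e_{11}$ commutes
with $N$. The projection $w^*w$ has finite trace and commutes with $\rho(N)$, so it lies
in $\AAA^\infty$ by Lemma~\ref{lem_commutant}. Hence $w^*yw=w^*w\rho(y)\in\AAA^\infty$.
\end{proof}

\begin{proposition}\label{prop_position}
Let $\theta:P\to\Phi$ be a homomorphism such that $p=\theta(1)$ has finite trace. There
is a partial isometry $V\in\Phi^\infty$ such that
\[
  VV^*=p\otimes e_{11},\qquad V^*V\in A^\infty,\qquad
  V^*\theta(x)V=(V^*V)x\quad(x\in P).
\]
\end{proposition}

\begin{proof}
Assume $p\neq0$, and take $Q_1,Q_2$ as in (P2). By Lemma~\ref{lem_uniform},
$\vartheta_s$ converges uniformly on the unitaries of $\theta(Q_2)$. The same is then
true for $\theta(Q_2)p'$, for every non-zero projection
$p'\in\theta(Q_2)'\cap p\Phi p$. By Lemma~\ref{lem_intertwine} and a maximality
argument, there are countably many partial isometries $w_n$ whose left supports commute
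with $\theta(Q_2)$ and add up to $p\otimes e_{11}$, and such that
$w_n^*\theta(Q_2)w_n\subset\AAA^\infty$. Using isometries of $\ell^2$, we make their
right supports orthogonal.

Put $W=\sum_nw_n$ and $\rho=W^*\theta(\cdot)W$. Then $\rho$ is a homomorphism,
$\rho(1)$ has finite trace and $\rho(Q_2)\subset\AAA^\infty$.
Lemma~\ref{lem_commutant} gives $\rho(Q_1)\subset\AAA^\infty$. A second application of
that lemma, together with (P2), gives $\rho(P)\subset\AAA^\infty=L^\infty(Y,P^\infty)$.

Disintegrate $\rho$ on a separable, weakly dense, unital C$^*$-subalgebra of $P$ into
*-homomorphisms $\rho_\omega$, $\omega\in Y$, with values in $P^\infty$. For $f\in A_+$,
the functional $\Tr(f\rho(\cdot))$ is a finite normal trace on $P$, hence a multiple of
$\tau$. So, for almost every $\omega$, $\Tr\circ\rho_\omega$ is a finite multiple of
$\tau$, and $\rho_\omega$ extends normally to $P$.

By (P1), there are a partial isometry $U_\omega\in P^\infty$ and a projection
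$e_\omega\in B(\ell^2)$ such that $U_\omega U_\omega^*=\rho_\omega(1)$ and
$U_\omega^*\rho_\omega(x)U_\omega=x\otimes e_\omega$ for all $x\in P$. These are Borel
conditions, since they can be tested on a countable set of elements $x$. By the
Jankov--von Neumann theorem, $U_\omega$ can be chosen measurably. The field
$(U_\omega)$ defines $U\in\AAA^\infty$, and $V=WU$ has the required properties.
\end{proof}

\end{document}
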